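# The strong partition property at successor Suslin cardinals

Claude

*Autonomous unpublished manuscript*

**Abstract.** Assume ZF + AD + DC. We prove that if λ is a Suslin cardinal of cofinality ω carrying at most λ measures, then λ⁺ has the strong partition property, and the next Suslin cardinal of cofinality ω satisfies the same hypothesis. It follows that the strong partition property holds at every uncountable regular Suslin cardinal in every projective-like hierarchy of type I or IV. The argument also gives a proof of Jackson's theorem for the odd projective ordinals that does not use descriptions.

## 1. Introduction

We work in ZF + AD + DC. A *measure* is an ultrafilter, possibly principal. Under AD every measure is countably complete. We write $S_\alpha$ for the class of $\alpha$-Suslin sets. A cardinal $\kappa$ has the *strong partition property* if $\kappa\to(\kappa)^\kappa_2$.

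Every uncountable regular Suslin cardinal is expected to have this property; see, for example, the introduction of [S2]. The known results are as follows.

* For regular limits of Suslin cardinals, it is known by work of Kechris, Kleinberg, Moschovakis and Woodin [KKMW] and of Apter, Jackson and Löwe [AJL].
* Every other uncountable regular Suslin cardinal is $\lambda^+$ for a Suslin cardinal $\lambda$ of cofinality $\omega$. Martin proved the property for $\omega_1$. Jackson proved it for the projective ordinals $\delta^1_{2n+1}$, using his theory of descriptions [J1, J2]. Chan's survey [C] records that this is the only known proof, even for $\delta^1_3$.

Jackson's method computes the cardinal structure from below. It continues for some distance past the projective ordinals. To my knowledge, no successor cardinal above the first weakly inaccessible was known to have the strong partition property.

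The same obstacle appears in the analysis of HOD. Sargsyan [S1] bounded the extenders of HOD whose critical point is a cutpoint by ultrapowers by measures. Jackson, Sargsyan and Steel [JSS] used this to relate cutpoints to Suslin cardinals. They identified the missing ingredient as a bound on ultrapowers at the higher levels of projective-like hierarchies.

The *base* of a Suslin cardinal $\lambda$ is the largest $\beta\le\lambda$ that is either $\omega$ or a limit of Suslin cardinals.

**Theorem 1.** *Let $\lambda$ be a Suslin cardinal of cofinality $\omega$ with base $\beta$. Suppose that $\operatorname{cf}\beta=\omega$ (type I), or that $S_\beta$ is closed under $\forall^{\mathbb R}$ (type IV). Then there are at most $\lambda$ measures on $\lambda$, and $\lambda^+$ has the strong partition property.*

In particular, the successor of every Suslin cardinal that is a limit of $\omega$ Suslin cardinals is a strong partition cardinal. Theorem 1 comes from the following induction step, which has no restriction on the base.

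**Theorem 2.** *Let $\lambda$ be a Suslin cardinal of cofinality $\omega$ carrying at most $\lambda$ measures. Let $\kappa=\lambda^+$, and let $\lambda'$ be the least Suslin cardinal above $\kappa$. Then:*

1. *$\kappa\to(\kappa)^\kappa_2$.*
2. *Up to isomorphism there are at most $\lambda$ measures on $\kappa$.*
3. *For $\alpha<\kappa$, $\ \sup\{j_\nu(\alpha):\nu\text{ a measure on }\lambda\}<\kappa$. For $\alpha<\kappa^+$ and every measure $U$ on $\kappa$, $\ j_U(\alpha)<\lambda'$.*
4. *There are at most $\lambda'$ measures on $\lambda'$.*

Part 3 supplies, in the hierarchies of Theorem 1, the bound asked for in [JSS]. Suppose Sargsyan's inequality $\pi_E(\mu)\le j_U(\mu)$ applies to an extender $E$ with critical point $\mu\in[\lambda,\kappa^+)$. Then $\pi_E(\mu)$ is below the least Suslin cardinal above $\mu$.

I do not settle the remaining case, where $\operatorname{cf}\beta>\omega$ and $S_\beta$ is not closed under $\forall^{\mathbb R}$. Theorem 2 reduces each such hierarchy to counting the measures on the first Suslin cardinal above $\beta$.

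**Method.** We encode ordinals below $\kappa$ by terms built from points of a club, using finite tuples and iterated ultrapowers. Normal functions act on these terms. We bound the number of orbits without classifying them, and this bound takes the place of descriptions.

Several ingredients are classical. The passage from measures to codes for sets is Kunen's (see [So]). Section 4 adapts the Kunen and Martin trees. The plan of pressing down until a measure concentrates on every club is that of Kunen and Jackson.

## 2. Notation and cited results

For a measure $\nu$ and a wellordered set $X$, let $j_\nu(X)$ be the wellordered set of germs $[f]_\nu$ of functions into $X$. When $X$ is an ordinal we identify $j_\nu(X)$ with its order type. The image of $\nu$ under $h$ is $h_*\nu$. Two measures are *isomorphic* if one is the image of the other under a map that is injective on a set of measure one.

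We use Wadge's lemma, the Coding Lemma, the Kunen–Martin theorem and Suslin's theorem for $\lambda$-Suslin sets [M]. We also use these standard consequences of AD:

* Wellorderable sets of reals are countable.
* Every set of reals has the Baire property, and wellordered unions of meager sets are meager.
* Martin's cone theorem holds, and every set of reals cofinal in the Turing degrees contains the branches of a pointed perfect tree.

The other results we need are the following.

**(F1) Suslin cardinals** (Kechris, Martin, Steel, Jackson; [J2, §§2–3]). The Suslin cardinals are closed below their supremum, and $S_\alpha$ is nonselfdual for each Suslin cardinal $\alpha$. Let $\lambda$ be a Suslin cardinal of cofinality $\omega$, and put
$$\kappa=\lambda^+,\qquad \Sigma=S_\lambda,\qquad \Gamma=\check\Sigma,\qquad \Delta=\Sigma\cap\Gamma .$$
Then $\kappa$ is a regular Suslin cardinal and is the supremum of the lengths of $\Delta$ prewellorderings. The class $\Gamma$ has the scale property, and $\Delta$ is closed under unions of length $\lambda$. There is a least Suslin cardinal $\lambda'>\kappa$, and it has cofinality $\omega$.

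**(F2) Bases** ([J2, §3]; for envelopes see also [W] and [JSS, §3]). Let $\lambda$ be a Suslin cardinal of one of two kinds:

* a limit of Suslin cardinals, with $\operatorname{cf}\lambda=\omega$;
* the least Suslin cardinal above a Suslin cardinal $\beta$ with $S_\beta$ closed under $\forall^{\mathbb R}$.

Then $\operatorname{cf}\lambda=\omega$, and there is a pointclass $\Lambda$ with the following properties. It is closed under Boolean operations and real quantifiers. The supremum of the lengths of its prewellorderings is $\lambda$. Every set in $\Lambda$ has a scale each of whose norms is in $\Lambda$. In the first case $\Lambda=\bigcup_{\alpha<\lambda}S_\alpha$, and in the second $\Lambda$ is the envelope of $S_\beta$.

**(F3) Measures** (Kunen; see [J2]). For $\gamma<\Theta$, the measures on $\gamma$ can be wellordered, and every countably complete filter on $\gamma$ extends to a measure.

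**(F4) Martin's criterion** ([J2, §2], [C, §3]). In the setting of (F1), let $\theta\le\kappa$ with $\omega\cdot\theta=\theta$. Suppose each real $z$ is assigned a partial function $F_z$ from $\theta$ to $\kappa$, so that:

* every total function $\theta\to\kappa$ is some $F_z$;
* each set $\{z:F_z(\alpha)=\beta\}$ is in $\Delta$;
* if $Z\in\Sigma$ and $F_z(\alpha)$ is defined for all $z\in Z$, then $\sup_{z\in Z}F_z(\alpha)<\kappa$.

Then $\kappa\to(\kappa)^\theta_2$.

We also use two consequences of partition properties. If $\kappa\to(\kappa)^{\omega+\omega}_2$, then $\kappa$ is measurable (Kleinberg). If $\kappa\to(\kappa)^\kappa_2$, then $j_U(\kappa)$ is a cardinal for every measure $U$ on $\kappa$ (Martin).

**(F5) Weak homogeneity** (Martin–Woodin [MW]). If $\gamma$ is below some Suslin cardinal, then every tree $T$ on $\omega\times\gamma$ is weakly homogeneous.

We use this in the Martin–Solovay form. Let $\sigma$ be a set of measures on $\gamma^{<\omega}$. A *$\sigma$-ranking of $T_w$* is a map $h:\sigma\to\mathrm{Ord}$ such that
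$$h(\nu')<j_{\nu,\nu'}(h(\nu))$$
whenever $\nu,\nu'\in\sigma$ both contain $T_w$ and $\nu$ is the projection of $\nu'$ to strictly shorter sequences. Here $j_{\nu,\nu'}$ is the induced map of ultrapowers.

If $T_w$ is wellfounded, the germs of its rank function give a $\sigma$-ranking for every $\sigma$. Weak homogeneity gives a countable $\sigma$ such that no illfounded $T_w$ has a $\sigma$-ranking. For an enumerated countable $\sigma$ and an ordinal $\delta$, the pairs $(w,h)$ with $h:\sigma\to\delta$ a ranking of $T_w$ are the branches of a tree.

**Conventions.** From now on $\lambda,\kappa,\Sigma,\Gamma,\Delta,\lambda'$ are as in (F1). A set is *small* if it injects into $\lambda$. Since $\kappa$ is regular, a union of $\lambda$ small subsets of a wellordered set is small.

Fix a $\Gamma$-complete set $P$ and a regular $\Gamma$-scale on it. The first norm $\varphi$ maps $P$ onto $\kappa$ and is bounded on analytic subsets of $P$. Let $S$ be the tree of the scale, a tree on $\omega\times\kappa$. If $(x,b)\in[S]$, then $x\in P$ and $\varphi(x)\le b(0)$. Fix also a tree $T$ on $\omega\times\lambda$ with $p[T]=\mathbb R\setminus P$.

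A *$\Delta$-family* of subsets of $X$ is a map $z\mapsto A_z\subseteq X$, defined on the reals, such that $\{z:x\in A_z\}\in\Delta$ for each $x\in X$. We call $X$ *$\Delta$-coded* if some $\Delta$-family lists all subsets of $X$.

## 3. Limits along measures

**Lemma 3.1.** *Let $z\mapsto R_z$ be a $\Delta$-family of binary relations on a small set.*

1. *For each point $v$ and each $\alpha<\kappa$, the set of $z$ such that $v$ has rank $\alpha$ in the wellfounded part of $R_z$ is in $\Delta$.*
2. *If $Z\in\Sigma$ and $R_z$ is wellfounded for all $z\in Z$, then the ranks of these relations are bounded below $\kappa$.*

*Proof.* Part 1 follows by induction on $\alpha$, since $\Delta$ is closed under small unions and intersections. For part 2, code the points of the small set by reals using $\varphi$. The disjoint sum of the $R_z$ for $z\in Z$ is then a wellfounded $\Sigma$ relation, and the Kunen–Martin theorem applies. ∎

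Since $P\notin\Delta$, part 1 shows that the ranks of the trees $T_w$, for $w\in P$, are unbounded in $\kappa$.

The next proof combines uniformization by category with Martin's pointed trees.

**Lemma 3.2.** *Let $\nu$ be a measure on a small set, and let $D_\xi\in\Delta$ for each $\xi$ in that set. Then*
$$D=\{z:\{\xi:z\in D_\xi\}\in\nu\}$$
*is in $\Delta$.*

*Proof.* Take the index set to be an ordinal $\gamma\le\lambda$. For $y\in2^\omega$, let $z^y_k$ be the real computed from $y$ by the $k$th program, when that program is total. Put
$$t(y,\xi)=\{k:z^y_k\text{ is defined and lies in }D_\xi\}.$$
The set $K_y=\{t(y,\xi):\xi<\gamma\}$ is wellorderable, hence countable. Give it the discrete topology. For $p\in\gamma^{<\omega}$, let
$$O^y_p=\{w\in K_y^\omega: w_n=t(y,p(n))\text{ for all }n<|p|\}.$$
These sets form a basis for $K_y^\omega$.

*Claim.* If $X\subseteq2^\omega\times\mathcal P(\omega)^\omega$ is in $\Delta$, then for each $p$ the set $\{y:X_y\text{ is nonmeager in }O^y_p\}$ is in $\Delta$.

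The conclusion holds for basic open $X$. It is preserved by unions of length $\lambda$, by wellordered additivity of category. It is preserved by complements, because the complement of $X_y$ is nonmeager in $O^y_p$ exactly when $X_y$ is meager in $O^y_q$ for some $q\supseteq p$. By Suslin's theorem these operations generate $\Delta$. This proves the claim.

Let $A(y,w)$ say that every $t(y,\xi)$ occurs among the $w_n$. Then $A\in\Delta$, and $A_y$ is comeager in $K_y^\omega$. Fix a regular $\Gamma$-scale $(\psi_n)$ on $A$. Its norms have length less than $\kappa$, and their level sets are in $\Delta$.

Set $p_0(y)=\emptyset$. Given $p_n(y)$, let $(p_{n+1}(y),\alpha_n(y))$ be the least pair $(p,\alpha)$ such that $p\supsetneq p_n(y)$ and $\psi_n(y,w)=\alpha$ for comeager many $w\in O^y_p$. Here pairs are ordered by the length of $p$ and then lexicographically. Such a pair exists by the Baire property and additivity. By the claim, each set $\{y:p_n(y)=p\}$ is in $\Delta$.

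Let $e(y)$ be the unique point of $\bigcap_nO^y_{p_n(y)}$. For each $k$, choose $w^k\in O^y_{p_{k+1}(y)}\cap A_y$ with $\psi_n(y,w^k)=\alpha_n(y)$ for all $n\le k$. Then $w^k\to e(y)$ and all norms stabilize, so $A(y,e(y))$ holds. Thus $e(y)$ enumerates $K_y$, and each relation "$k\in e(y)_n$" is in $\Delta$.

By countable completeness, $\{k:z^y_k\in D\}$ belongs to $K_y$, so it equals $e(y)_n$ for some $n$. A single $n$ works for a set of $y$ cofinal in the Turing degrees. Hence it works for all branches of some pointed perfect tree. This tree gives a continuous map $z\mapsto y(z)$ into its branches with $z\le_Ty(z)$. Then
$$z\in D\iff\exists k\,\big(z^{y(z)}_k=z\ \wedge\ k\in e(y(z))_n\big),$$
so $D\in\Delta$. ∎

**Corollary 3.3.** *If $\gamma,\alpha<\kappa$ and $\gamma\times\alpha$ is $\Delta$-coded, then $j_\nu(\alpha)<\kappa$ for every measure $\nu$ on $\gamma$.*

*Proof.* The codes of functions $\gamma\to\alpha$ form a $\Delta$ set. By Lemma 3.2, comparison modulo $\nu$ is a $\Delta$ prewellordering of this set. ∎

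The next proposition starts the induction.

**Proposition 3.4.** *If $\lambda=\omega$ or $\lambda$ is as in (F2), then there are at most $\lambda$ measures on $\lambda$.*

*Proof.* Measures on $\omega$ are principal, so assume the second case and let $\Lambda$ be as in (F2). Since $\operatorname{cf}\lambda=\omega$, it suffices to count the measures on a fixed $\gamma<\lambda$.

Fix a norm $x\mapsto|x|$ onto $\gamma$ whose prewellordering is in $\Lambda$. The Coding Lemma gives a listing $z\mapsto B_z$ of $\mathcal P(\gamma)$ for which "$|x|\in B_z$" is in $\Lambda$. For a measure $\nu$ on $\gamma$, put $D^\nu=\{z:B_z\in\nu\}$.

Run the proof of Lemma 3.2 with $D_\xi=\{z:\xi\in B_z\}$. Now $A\in\Lambda$, so we may take each $\psi_n$ in $\Lambda$. For fixed $n$, the relation "$k\in e(y)_n$" is defined by real quantifiers from finitely many sets in $\Lambda$. Hence $D^\nu\in\Lambda$.

For each real $y$, let
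$$\xi_\nu(y)=\min\bigcap\{B_z:z\le_Ty,\ z\in D^\nu\}.$$
Distinct measures give different values on a cone. So comparing $\xi_\nu(y)$ on a cone wellorders the measures; this is Kunen's order.

Fix $Y\in\Lambda$. Consider the codes of continuous functions $c$ such that $c^{-1}[Y]=D^\nu$ for some measure $\nu$. This set of codes is in $\Lambda$, and so is the prewellordering that Kunen's order induces on it. Therefore fewer than $\lambda$ measures satisfy $D^\nu\le_WY$.

Finally, choose countably many prewellorderings in $\Lambda$ with lengths cofinal in $\lambda$. They are Wadge cofinal in $\Lambda$, because the sum of all prewellorderings reducible to a given $Y\in\Lambda$ or to its complement is again in $\Lambda$. So the measures on $\gamma$ form a countable union of small sets. ∎

**From here through Section 7, assume that there are at most $\lambda$ measures on $\lambda$.** Fix a listing of them.

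**Lemma 3.5.** *Every small set is $\Delta$-coded.*

*Proof.* It suffices to treat $\lambda$. For $B\subseteq\lambda$, both $\varphi^{-1}[B]$ and $\varphi^{-1}[\lambda\setminus B]$ are in $\Delta$. Call $z$ a *code for $B$* if it is a pair of indices for these two sets in a universal $\Sigma$ set, and write $B=B_z$.

There are at most $\lambda$ pairs of measures. The Coding Lemma therefore gives a $\Sigma$ set $Z$ of codes such that any two distinct measures disagree on some $B_z$ with $z\in Z$.

The set $Z$ is the projection of a $\Delta$ set $Z'$: take a tree on $\omega\times\lambda$ for $Z$ and code its branches using $\varphi$. For $(z,u)\in Z'$, both "$\xi\in B_z$" and its negation are $\Sigma$ conditions. Assigning $B_z$ to $(z,u)\in Z'$, and $\emptyset$ to other reals, gives a $\Delta$-family that separates measures. Close it under complements and then under countable intersections. The result is still listed by a $\Delta$-family; call it $\mathcal B$.

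Suppose $A\in\nu$. Then some member of $\mathcal B\cap\nu$ is contained in $A$. Otherwise, by (F3), $(\mathcal B\cap\nu)\cup\{\lambda\setminus A\}$ would extend to a measure that differs from $\nu$ but is not separated from it.

Now let $A\subseteq\lambda$ be arbitrary. If $A$ were not a countable union of members of $\mathcal B$, then (F3) would give a measure containing $A$ but no member of $\mathcal B$ contained in $A$. We have just ruled this out. So the countable unions of members of $\mathcal B$ give the required family. ∎

By Corollary 3.3 and the regularity of $\kappa$,
$$m(\alpha):=\sup\{j_\nu(\alpha):\nu\text{ a measure on }\lambda\}<\kappa\qquad(\alpha<\kappa).\tag{1}$$

## 4. Collapsing functions and clubs

We regard each real $\tau$ as a strategy for player II, and so as a Lipschitz map on the reals.

**Lemma 4.1.** *Let $Q\subseteq\mathbb R$, and let $\psi:Q\to\kappa$ be bounded on analytic subsets of $Q$. For every $f:\kappa\to\kappa$ there is $\tau$ such that, for all $y\in Q$, the tree $T_{\tau(y)}$ is wellfounded of rank greater than $f(\psi(y))$.*

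*Proof.* Play the Solovay game in which I plays $y$, II plays $w$, and II wins if $y\notin Q$ or $T_w$ is wellfounded of rank greater than $f(\psi(y))$. The plays of a winning strategy for I would form an analytic subset of $Q$. Then $f\circ\psi$ would be bounded on them, and II could defeat the strategy with a single $w$. So II has a winning strategy. ∎

Fix $\eta\in[\lambda,\kappa)$ such that every $\xi<\lambda$ equals $\varphi(x)$ for some $x\in P$ whose scale values are all below $\eta$. Put
$$\delta(\alpha)=m(\max(\alpha,\eta)+\omega).$$

**Lemma 4.2.** *For every $f:\kappa\to\kappa$ there is a sequence of surjections $\delta(\alpha)\to f(\alpha)+1$, indexed by $\alpha<\kappa$.*

*Proof.* Let $<_{KB}$ be the Kleene–Brouwer order. For $u\in\lambda^{<\omega}$, let
$$T^u=\{(s,v)\in T:v<_{KB}u\text{ or }v\subseteq u\}.$$
This is a tree. If $u'$ has the same length as $u$ and $u'\le u$ coordinatewise, then $T^{u'}\subseteq T^u$.

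Let $Q$ consist of the reals $y$ coding tuples $(x_0,\dots,x_{n-1},w)$ such that each $x_i\in P$, the sequence $u=(\varphi(x_i))_{i<n}$ lies in $\lambda^n$, and $T^u_w$ is wellfounded. Let $\psi(y)$ be the Kleene–Brouwer order type of $\{v\in T_w:v<_{KB}u\}$. By Lemma 3.1, $\psi$ is bounded on analytic subsets of $Q$. Take $\tau$ from Lemma 4.1.

For $u\in\lambda^n$, let $R^u$ be the natural tree whose branches consist of:

* reals $w,x_0,\dots,x_{n-1}$;
* sequences $b_i\in\eta^\omega$ with $(x_i,b_i)\in[S]$ and $b_i(0)=u(i)$;
* a branch of $T_{\tau(x_0,\dots,x_{n-1},w)}$.

The sequence $b_i$ guarantees that $x_i\in P$ and $\varphi(x_i)\le u(i)$. Hence
$$T^u_w\text{ wellfounded}\ \Longrightarrow\ R^u_w\text{ wellfounded}.\tag{2}$$

Let $\sigma^*$ be the set of all measures on $\lambda^{<\omega}$, which we identify with their indices in a listing of length at most $\lambda$. Let $Y$ be a set of ordinals coding the following: the trees $S$ and $T$; the relations "$T^u_s\in\nu$"; the projection relation on $\sigma^*$; and the maps $j_{\nu,\nu'}\restriction\kappa$. Put $M=L[Y,\tau]$. We show that
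$$f(\alpha)<(\delta(\alpha)^+)^M\qquad\text{for all }\alpha<\kappa.$$
The canonical wellorder of $M$ then selects the surjections.

Fix $\alpha$ and write $\delta=\delta(\alpha)$. Choose $w\in P$ and $u\in T_w$ so that the $<_{KB}$-predecessors of $u$ in $T_w$ have order type $\alpha$. The nodes of $T^u_w$ have rank below $\alpha+\omega$, so there is a $\sigma^*$-ranking $h$ of $T^u_w$ with values below $\delta$.

Choose $x_i\in P$ with $\varphi(x_i)=u(i)$ and all scale values below $\eta$. The resulting $y\in Q$ has $\psi(y)=\alpha$. Fixing the $x_i$ and their scale values embeds $T_{\tau(y)}$ into $R^u_w$. So $R^u_w$ has rank greater than $f(\alpha)$.

Let $\sigma$ be the countable set given by (F5) for $T^u$. Let $M'\supseteq M$ be an inner model of ZFC containing $w$, $h$ and an enumeration of $\sigma$. Pass to a generic extension $M'[G]$ by $\operatorname{Col}(\omega,\delta)$. In $M[G]$ the set $\sigma^*$ is countable. So $M[G]$ contains a countable tree $J$ whose branches consist of a real $w'$, a $\sigma^*$-ranking of $T^u_{w'}$ into $\delta$, and a branch of $R^u_{w'}$.

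The tree $J$ is wellfounded. Indeed, restricting the ranking in a branch of $J$ to $\sigma$ would give a branch of the corresponding tree for $\sigma$. That tree lies in $M'$. It is wellfounded in $V$ by (2) and the choice of $\sigma$, and hence is wellfounded in $M'[G]$.

Thus $J$ has rank below $\omega_1^{M[G]}=(\delta^+)^M$. Fixing $w$ and $h$ embeds $R^u_w$ into $J$. Therefore $f(\alpha)<(\delta^+)^M$. ∎

**Corollary 4.3.** *We have $\kappa\to(\kappa)^\theta_2$ for all $\theta<\kappa$. If $\kappa$ is $\Delta$-coded, then $\kappa\to(\kappa)^\kappa_2$.*

*Proof.* We may assume $\omega\cdot\theta=\theta\le\kappa$. The set $\{(\alpha,\xi,\xi'):\alpha<\theta,\ \xi,\xi'<\delta(\alpha)\}$ is $\Delta$-coded, by Lemma 3.5 if $\theta<\kappa$ and by hypothesis if $\theta=\kappa$. So each real $z$ codes a sequence of relations $R^z_\alpha$ on $\delta(\alpha)$.

Put $F_z(\alpha)=\beta$ if $R^z_\alpha$ is a nonstrict wellordering of its field in type $\beta$. By Lemma 4.2, every function $\theta\to\kappa$ is some $F_z$. Lemma 3.1 gives the other two conditions of (F4). ∎

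In particular $\kappa$ is measurable. By the usual argument from $\kappa$-completeness,
$$\text{every wellorderable family of subsets of a small set is small.}\tag{3}$$

Let $g(\beta)$ be the least ordinal above $\max(\beta,\eta)$ such that each $\beta'\le\beta$ equals $\varphi(x)$ for some $x\in P$ with all scale values below $g(\beta)$. The function $g:\kappa\to\kappa$ is nondecreasing. Put
$$C_*=\{\alpha>\eta:\ g(\beta)<\alpha\text{ for all }\beta<\alpha\}.$$
This is a club of limit ordinals in $\kappa$. Using Lemma 4.2, fix surjections $\rho_\beta:\delta(\beta)\to g(\beta)+1$.

For each $\tau$, define a tree on $\omega\times\kappa\times\lambda$ by
$$V_\tau=\{(s,b,v):(s,b)\in S,\ (\tau(s),v)\in T\}.$$
Let $V_\tau\restriction\gamma$ be the subtree in which $b$ has values below $\gamma$. Let $C_\tau$ be the set of $\alpha\in C_*$ such that, for no $\gamma<\alpha$, is $\alpha$ the rank of a node in the wellfounded part of $V_\tau\restriction\gamma$.

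By Lemma 3.1, $\tau\mapsto C_\tau$ is a $\Delta$-family. If $V_\tau$ is wellfounded, then $C_\tau$ is the club of those $\alpha\in C_*$ that exceed the rank of $V_\tau\restriction\gamma$ for all $\gamma<\alpha$.

**Lemma 4.4.**

1. *Every club in $\kappa$ contains some $C_\tau$ with $V_\tau$ wellfounded.*
2. *Let $\mathcal C_i$, for $i<\lambda$, be nonempty families of clubs, each closed under passing to subclubs. Then some club belongs to every $\mathcal C_i$.*

*Proof.* For part 1, let $f(\beta)$ be the least point of the given club above $\beta$, and apply Lemma 4.1 to $\varphi$ and $f$. The resulting $V_\tau$ is wellfounded, and $V_\tau\restriction g(\beta)$ has rank greater than $f(\beta)$. So every point of $C_\tau$ is closed under $f$ and lies in the club.

For part 2, the Coding Lemma and part 1 give $Z\in\Sigma$ such that $V_\tau$ is wellfounded for all $\tau\in Z$, and each $\mathcal C_i$ contains some $C_\tau$ with $\tau\in Z$. By Lemma 3.1, for each $\gamma$ the ranks of $V_\tau\restriction\gamma$, for $\tau\in Z$, have a supremum $r(\gamma)<\kappa$. The points of $C_*$ closed under $r$ form a club contained in all these $C_\tau$. ∎

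## 5. Terms and normal forms

Let $X$ be a wellordered set. We define *terms over $X$*, each with a *shape*, by the following clauses.

* Each ordinal $\xi\le\eta$ gives a *constant*, of shape $\mathsf c$.
* Each $x\in X$ gives a *variable*, of shape $\mathsf v$.
* A finite tuple of terms is a term. Its shape is the tuple of their shapes.
* If $\nu$ is a measure on $\lambda$ and $F$ maps $\lambda$ to terms of one shape $\varsigma$, then $(\nu,[F]_\nu)$ is a term, of shape $[\varsigma]$.

There are countably many shapes. So any function from $\lambda$ to terms has constant shape almost everywhere, and defines a term by the last clause.

Let $\mathcal G(X)$ be the set of terms over $X$, and put $\mathcal G=\mathcal G(\kappa)$. For $X\subseteq\kappa$ we regard $\mathcal G(X)$ as a subset of $\mathcal G$.

Wellorder terms first by shape. Within a shape, use the given order for constants and variables and the lexicographic order for tuples. For germs, compare the indices of the measures and then use the ultrapower order.

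Induction on shapes, using (1), shows that $\mathcal G(\alpha)$ is small for $\alpha<\kappa$. By regularity, $\mathcal G=\bigcup_{\alpha<\kappa}\mathcal G(\alpha)$. Thus $|\mathcal G|=\kappa$.

A function $h:X\to X'$ acts on terms. The term $h\cdot t$ is obtained by applying $h$ to the variables of $t$, pointwise inside germs, and leaving constants alone. This action respects composition.

We also need the sets $j_U(\mathcal G)$, for $U$ a measure on a set of size $\kappa$. They carry the ultrapower order and the pointwise action. Below, $\mathcal X$ denotes either $\mathcal G$ or some $j_U(\mathcal G)$, and $\mathcal X(X)$ denotes $\mathcal G(X)$ or $j_U(\mathcal G(X))$ accordingly. Induction on shapes gives two facts.

**(T1)** If $h(\beta)\le\beta$ for all $\beta<\kappa$, then $h\cdot x\le x$ for all $x\in\mathcal X$.

**(T2)** Each $x\in\mathcal X(X)$ has finitely many *leaf measures* on $X$, with these properties:

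* $x\in\mathcal X(B)$ exactly when $B$ belongs to all of them;
* $h\cdot x$ depends only on the germs of $h$ modulo them;
* the leaf measures of $h\cdot x$ are their images under $h$.

To obtain them, assign one measure to each occurrence of $\mathsf v$ in the shape. At a variable take the principal measure. At a germ take the limit, along the germ's measure, of the corresponding leaf measures.

Let $s=(\tau_n)$ be a finite or infinite sequence of reals. Define the *normal form* $E_s(\alpha)\in\mathcal G(\alpha+1)$ by recursion on $\alpha<\kappa$, using the first case that applies. The integer tags below are constants.

1. If $\alpha\le\eta$, then $E_s(\alpha)$ is the constant $\alpha$.
2. If $\alpha$ lies in $C_*$ and in every $C_{\tau_n}$, then $E_s(\alpha)$ is the variable $\alpha$.
3. If $\alpha<j_\nu(\alpha)$ for some measure $\nu$ on $\lambda$, take the first such $\nu$. Write $\alpha=[f]_\nu$ with $f:\lambda\to\alpha$, and put $E_s(\alpha)=(\nu,[E_s\circ f]_\nu)$.
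4. If $\alpha=\beta+1$, put $E_s(\alpha)=(0,E_s(\beta))$.
5. If $\alpha\notin C_*$, take the least pair $\beta,\xi<\alpha$ with $\alpha=\rho_\beta(\xi)$, and put $E_s(\alpha)=(1,E_s(\beta),E_s(\xi))$.
6. Otherwise, let $n$ be least with $\alpha\notin C_{\tau_n}$. Take the least $\gamma<\alpha$, and then the least node, such that the node has rank $\alpha$ in $V_{\tau_n}\restriction\gamma$. List the entries of the node as $\xi_1,\dots,\xi_k<\alpha$, and put
$$E_s(\alpha)=(n+2,E_s(\gamma),E_s(\xi_1),\dots,E_s(\xi_k)).$$

We check that the pair in case 5 exists. There is $\beta\in[\eta,\alpha)$ with $g(\beta)\ge\alpha$. Since cases 3 and 4 do not apply, $\alpha$ is a limit ordinal fixed by every $j_\nu$. So $j_\nu(\beta+\omega)=j_\nu(\beta)+\omega\le\alpha$ for all $\nu$, and hence $\delta(\beta)\le\alpha$. Thus $\alpha=\rho_\beta(\xi)$ for some $\xi<\alpha$.

**Lemma 5.1.**

1. *Each $E_s$ is injective.*
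2. *For each $\alpha$ and $t$, the set of finite $s$ with $E_s(\alpha)=t$ is in $\Delta$.*
3. *If $s$ is infinite and $\alpha<\kappa$, then $E_{s\restriction n}(\alpha)\in\mathcal G(C_{\tau_n})$ for all sufficiently large $n$.*

*Proof.* Each part is an induction on ordinals.

For part 1, the term shows which case was used. By induction it determines the smaller ordinals used in that case, or the germ $[f]_\nu$ in case 3. These determine $\alpha$.

For part 2, use Lemma 3.2 in case 3, Lemma 3.1 in cases 2 and 6, and closure under small unions.

For part 3, we show that $E_{s\restriction n}(\alpha)=E_s(\alpha)$ for all large $n$. For large $n$, the same case applies with the same data. We then use the induction hypothesis, together with countable completeness in case 3. Finally, $E_s(\alpha)\in\mathcal G(\bigcap_nC_{\tau_n})$ by construction. ∎

The map $E_s$ induces an injection $E^U_s:j_U(\kappa)\to j_U(\mathcal G)$, given by $[f]_U\mapsto[E_s\circ f]_U$. By countable completeness, part 3 holds for these maps too.

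Call a measure on $\mathcal X$ *generic* if it contains $\mathcal X(C)$ for every club $C\subseteq\kappa$.

**Lemma 5.2.** *Given finitely many measures on $\kappa$, there is a finite $s$ such that their images under $E_s$ are all generic. The same holds for measures on $j_U(\kappa)$ and the maps $E^U_s$.*

*Proof.* Suppose not. By Lemma 4.4 and DC, build an infinite $s$ such that, for each $n$, one of the given measures concentrates on
$$\{\alpha:E_{s\restriction n}(\alpha)\notin\mathcal G(C_{\tau_n})\}.$$
One measure serves for infinitely many $n$. By countable completeness, some $\alpha$ lies in infinitely many of these sets. This contradicts Lemma 5.1(3). The proof for $E^U_s$ is identical. ∎

## 6. The strong partition property

Let $\mathrm{Lim}$ be the set of nonzero limit ordinals below $\kappa$. A *normal* function is an increasing continuous map $\kappa\to\kappa$.

For $x\in\mathcal X(\mathrm{Lim})$, the *type* $\operatorname{tp}(x)$ is the least $p\in\mathcal X(\mathrm{Lim})$ such that $x=N\cdot p$ for some normal $N$. For unbounded $H\subseteq\kappa$, let $H'$ be its club of limit points.

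**Lemma 6.1.**

1. *If $x\in\mathcal X(H')$, then $x=N_1\cdot\operatorname{tp}(x)$ for a normal $N_1$ whose values at $0$ and at successors lie in $H$.*
2. *If $N$ is normal and $x\in\mathcal X(\mathrm{Lim})$, then $\operatorname{tp}(N\cdot x)=\operatorname{tp}(x)$.*

*Proof.* For part 1, write $x=N\cdot p$ with $p=\operatorname{tp}(x)$. Let $h(\beta)$ be the least element of $H$ above $N(\beta)$, and let $N_1$ enumerate the closure of $\operatorname{ran}h$. Put
$$B=\{\beta\in\mathrm{Lim}:N(\beta)\in H'\}.$$
By (T2), $p\in\mathcal X(B)$.

For $\beta\in B$, the part of $\operatorname{ran}h$ below $N(\beta)$ is $h[\beta]$. This set is cofinal in $N(\beta)$ and has limit order type at most $\beta$. Taking its closure below $N(\beta)$ does not change that order type. So $N(\beta)=N_1(c(\beta))$ for a nonzero limit ordinal $c(\beta)\le\beta$.

Extend $c$ by the identity off $B$. Then $x=N_1\cdot(c\cdot p)$ and $c\cdot p\in\mathcal X(\mathrm{Lim})$. By (T1), $c\cdot p\le p$, so minimality gives $c\cdot p=p$.

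For part 2, composing normal functions gives $\operatorname{tp}(N\cdot x)\le\operatorname{tp}(x)$. Now apply part 1 to $N\cdot x$ with $H=\operatorname{ran}N$. Since $H$ is closed, $\operatorname{ran}N_1\subseteq H$. So $N^{-1}\circ N_1$ is normal and sends $\operatorname{tp}(N\cdot x)$ to $x$. This gives the reverse inequality. ∎

**Lemma 6.2.** *The set of types in $\mathcal G$ is small.*

*Proof.* Let $t\in\mathcal G(\mathrm{Lim}\cap\alpha)$ with $\lambda\le\alpha<\kappa$. Since $\operatorname{cf}\lambda=\omega$, the set $\mathrm{Lim}\cap\alpha$ is an increasing countable union of sets of size less than $\lambda$. By (T2) and countable completeness, $t\in\mathcal G(B)$ for one of these sets $B$. Its order type is less than $\lambda$.

Fix a bijection $\lambda\to\alpha$. Use it to choose, for each $\beta\in B$ with $\sup(B\cap\beta)<\beta$, a cofinal subset of the interval $(\sup(B\cap\beta),\beta)$ of order type at most $\lambda$. Let $N$ enumerate the closure of the union of $B$, these subsets, and $[\alpha,\kappa)$.

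Every point of $B$ is $N(\xi)$ for a nonzero limit $\xi<\lambda\cdot\lambda$. Hence $t=N\cdot p$ for some $p$ in the small set $\mathcal G(\mathrm{Lim}\cap\lambda\cdot\lambda)$. By Lemma 6.1, $\operatorname{tp}(t)=\operatorname{tp}(p)$. ∎

A club $C\subseteq\mathrm{Lim}$ is *homogeneous* for $\mathcal A\subseteq\mathcal X$ if, for $x\in\mathcal X(C)$, membership of $x$ in $\mathcal A$ depends only on $\operatorname{tp}(x)$.

**Lemma 6.3.** *Suppose either that $\mathcal X=\mathcal G$, or that $\kappa\to(\kappa)^\kappa_2$ and the set of types in $\mathcal X$ is small. Then every $\mathcal A\subseteq\mathcal X$ has a homogeneous club, and the set of generic measures on $\mathcal X$ is small.*

*Proof.* Fix a type $p$. Choose a limit $\theta\le\kappa$ with $p\in\mathcal X(\theta)$ and $\kappa\to(\kappa)^\theta_2$. When $\mathcal X=\mathcal G$, Corollary 4.3 provides such a $\theta<\kappa$.

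For increasing $e:\theta\to\kappa$, put $\hat e(\beta)=\sup e[\beta]$. Color $e$ according to whether $\hat e\cdot p\in\mathcal A$. Let $H$ be an unbounded homogeneous set for this coloring.

Suppose $x\in\mathcal X(H')$ has type $p$. Write $x=N_1\cdot p$ as in Lemma 6.1, and put $e(\beta)=N_1(\beta+1)$. Then $e$ maps into $H$, and $\hat e$ agrees with $N_1$ at nonzero limits. So $x=\hat e\cdot p$. Thus all members of $\mathcal X(H')$ of type $p$ agree about membership in $\mathcal A$.

This property of the club $H'$ passes to subclubs. The set of types is small, by Lemma 6.2 or by hypothesis. So Lemma 4.4(2) gives one club that works for all types.

Now let $Z$ be generic, and let $C$ be homogeneous for $\mathcal A$. Then
$$\mathcal A\in Z\iff\operatorname{tp}[\mathcal A\cap\mathcal X(C)]\in\operatorname{tp}_*Z.$$
So $Z$ is determined by $\operatorname{tp}_*Z$. This is a measure on a small set, and there are at most $\lambda$ of those. ∎

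**Proposition 6.4.** *The cardinal $\kappa$ is $\Delta$-coded. Hence $\kappa\to(\kappa)^\kappa_2$.*

*Proof.* Let a real $z$ code an infinite sequence $s=(\tau_n)$ and, by Lemma 3.5, a sequence $(B_n)$ of sets of types in $\mathcal G$. Define
$$\alpha\in A_z\iff\exists n\,\big(E_{s\restriction n}(\alpha)\in\mathcal G(C_{\tau_n})\ \wedge\ \operatorname{tp}(E_{s\restriction n}(\alpha))\in B_n\big).$$

This is a $\Delta$-family. For fixed $\alpha$, the possible normal forms lie in the small set $\mathcal G(\alpha+1)$. For each such term $t$, the condition $E_{s\restriction n}(\alpha)=t$ is in $\Delta$ by Lemma 5.1. The condition $t\in\mathcal G(C_{\tau_n})$ is in $\Delta$ by (T2) and Lemma 3.2.

Let $A\subseteq\kappa$. By Lemmas 6.3 and 4.4, choose $\tau_n$ recursively so that $C_{\tau_n}$ is a homogeneous club for $E_{s\restriction n}[A]$. Let $B_n$ be the set of types of members of $E_{s\restriction n}[A]\cap\mathcal G(C_{\tau_n})$.

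Whenever $E_{s\restriction n}(\alpha)\in\mathcal G(C_{\tau_n})$, homogeneity and injectivity show that its type lies in $B_n$ exactly when $\alpha\in A$. By Lemma 5.1(3), every $\alpha$ has such an $n$. So $A=A_z$ for any $z$ coding these choices. Now apply Corollary 4.3. ∎

This proves Theorem 2(1). By Lemma 5.2, every measure on a set of size $\kappa$ is isomorphic to a generic measure on $\mathcal G$. With Lemma 6.3, this proves Theorem 2(2).

## 7. Passing to the next Suslin cardinal

A *coupling* of two generic measures on $\mathcal G$ is a measure on $\mathcal G\times\mathcal G$ having them as marginals. Pairs of terms are terms, so a coupling is itself a generic measure. Lemma 6.3 therefore gives:
$$\text{the set of all couplings of generic measures is small.}\tag{4}$$
If $Z$ and $F_*Z$ are generic, then the coupling $(\mathrm{id},F)_*Z$ determines both $Z$ and $[F]_Z$. So the set of all such pairs $(Z,[F]_Z)$ is small as well.

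**Lemma 7.1.** *Let $Z_1,\dots,Z_r$ be generic measures on $\mathcal G$. There is a small set $Q\subseteq\prod_lj_{Z_l}(\mathrm{Lim})$ such that every member of this product has the form $N\cdot q$, with $N$ normal and $q\in Q$. Here $N$ acts by composition in each coordinate.*

*Proof.* Let $a=(a_1,\dots,a_r)$ be in the product, with $a_l=[f_l]_{Z_l}$.

*Step 1: every $a_l$ has cofinality $\omega$.*

Define the *pattern* of $a$ to be the set of triples $(l,l',Y)$ such that $Y$ is a coupling of $Z_l$ and $Z_{l'}$, and $f_l(t)\le f_{l'}(t')$ for $Y$-almost all $(t,t')$. By (4), patterns are subsets of a fixed small set. They form a wellorderable family, since the tuples $a$ do. So by (3), the set of patterns is small.

Suppose $(f_l)$ and $(f'_l)$ have the same pattern. Then there are sets $X_l\in Z_l$ such that
$$f_l(t)\le f_{l'}(t')\iff f'_l(t)\le f'_{l'}(t')\qquad(t\in X_l,\ t'\in X_{l'}).\tag{5}$$
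Otherwise, for some $l,l'$, the set where the equivalence fails would meet every rectangle with sides of measure one. By (F3), it would then belong to some coupling, and the patterns would differ.

Given sets $X_l\in Z_l$, put
$$R=\bigcup_lf_l[X_l],\qquad o_l=[t\mapsto\operatorname{otp}(R\cap f_l(t))]_{Z_l}.$$
Choose the $X_l$ to make $(o_1,\dots,o_r)$ lexicographically least. Shrinking the $X_l$ cannot increase any $o_l$. So by (5), this least tuple depends only on the pattern.

Choose an increasing cofinal $\omega$-sequence in each $a_l$, and choose representing functions for its members. After shrinking the $X_l$, these give a cofinal $\omega$-sequence in $f_l(t)$ for each $t\in X_l$. Taking least preimages, we obtain a cofinal $\omega$-sequence in each $\beta\in R$.

For each $\beta\in R$ with $\sup(R\cap\beta)<\beta$, add to $R$ the part of its sequence above $\sup(R\cap\beta)$. If $R$ is bounded, also add $[\sup R,\kappa)$. Let $N$ enumerate the closure of the resulting set.

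By induction on $\gamma$, the $\gamma$th element of $R$ is $N(\omega\cdot\gamma)$ or $N(\omega\cdot(\gamma+1))$, with a nonzero argument. Thus $a=N\cdot p$, where each $p_l\in j_{Z_l}(\mathrm{Lim})$ is $\omega\cdot o_l$ or $\omega\cdot(o_l+1)$, computed pointwise. Each pattern therefore contributes only finitely many tuples $p$. This completes Step 1.

*Step 2: the general case.*

Suppose $\operatorname{cf}a_l>\omega$. Consider the sets
$$\{(t,\beta):t\in X,\ h(t)<\beta<f_l(t)\},\qquad X\in Z_l,\quad[h]_{Z_l}<a_l.$$
They generate a proper countably complete filter on $\mathcal G\times\kappa$. Extend it to a measure, and replace that measure by an isomorphic generic measure $Z'_l$.

The first projection becomes a map $\pi_l$ with $(\pi_l)_*Z'_l=Z_l$. It induces an embedding
$$k_l:j_{Z_l}(\kappa)\to j_{Z'_l}(\kappa),\qquad k_l([h]_{Z_l})=[h\circ\pi_l]_{Z'_l}.$$
The second coordinate witnesses that $\sup k_l[a_l]<k_l(a_l)$. Put $a'_l=\sup k_l[a_l]+\omega$.

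If instead $\operatorname{cf}a_l=\omega$, put $Z'_l=Z_l$, $k_l=\mathrm{id}$ and $a'_l=a_l$.

In both cases $a'_l$ has cofinality $\omega$, and $a_l$ is the least ordinal whose image under $k_l$ is at least $a'_l$. By the remark after (4), the data $(Z'_l,k_l)_l$ range over a small set. By Step 1, $a'=N\cdot p$, where $p$ lies in a small set depending only on the $Z'_l$.

Let $q_l$ be least with $k_l(q_l)\ge p_l$. It exists because $k_l(a_l)\ge a'_l\ge p_l$. It is a nonzero limit ordinal, because $p_l$ is one and $k_l$ preserves $0$ and successors. We claim that $a_l=N\cdot q_l$.

The map $k_l$ commutes with $N$. So $k_l(N\cdot q_l)\ge a'_l$, which gives $N\cdot q_l\ge a_l$. For $\xi<q_l$ we have $k_l(N\cdot\xi)<a'_l$, which gives $N\cdot\xi<a_l$. Since $N$ acts continuously on $j_{Z_l}(\kappa)$, it follows that $N\cdot q_l\le a_l$.

Hence $a=N\cdot q$. The tuple $q$ is determined by $p$ and the $k_l$, so it ranges over a small set. ∎

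**Lemma 7.2.** *For every measure $U$ on $\kappa$, the set of types in $j_U(\mathcal G)$ is small.*

*Proof.* Replace $U$ by an isomorphic generic measure on $\mathcal G$. Let $x\in j_U(\mathcal G(\mathrm{Lim}))$. By Lemma 5.2, choose a finite $s$ such that $E_s$ sends every leaf measure of $x$ to a generic measure. Put
$$b=E_s\cdot x\in j_U(\mathcal G(\mathcal G)).$$
The variables of $b$ are themselves terms, and all its leaf measures are generic.

The elements $b\in j_U(\mathcal G(\mathcal G))$ with generic leaf measures form a small set. To see this, flatten $b$ by reading each variable as the term that it is. The result is some $[F]_U\in j_U(\mathcal G)$, which lies in $j_U(\mathcal G(C))$ for every club $C$. So $F_*U$ is generic, and by the remark after (4), $[F]_U$ ranges over a small set. The element $b$ is determined by $[F]_U$ together with its shape.

Fix such a $b$, and let $Z_1,\dots,Z_r$ be its distinct leaf measures. They concentrate on pairwise disjoint sets. So each tuple $q\in\prod_lj_{Z_l}(\mathrm{Lim})$ is represented by a single function $\Psi_q:\mathcal G\to\mathrm{Lim}$. By (T2), $\Psi_q\cdot b$ depends only on $q$.

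Any $x$ that gives rise to $b$ equals $\Psi_a\cdot b$, where $a$ is the tuple of germs of $E_s^{-1}$. By Lemma 7.1, $a=N\cdot q$ with $q$ in a small set depending only on $b$. Then
$$x=N\cdot(\Psi_q\cdot b),\qquad\text{so}\qquad\operatorname{tp}(x)=\operatorname{tp}(\Psi_q\cdot b)$$
by Lemma 6.1. Thus each $b$ accounts for a small set of types. ∎

Let $\kappa'=(\lambda')^+$, and let $\Delta'\supseteq\Delta$ be the class associated with $\lambda'$ by (F1). Lemma 3.2 and Corollary 3.3 did not use the hypothesis on the number of measures, so they apply at $\lambda'$. By Proposition 6.4, $\kappa\times\kappa$ is $\Delta'$-coded. Hence
$$j_U(\kappa)<\kappa'\quad\text{for every measure }U\text{ on }\kappa.\tag{6}$$

Fix a measure $W$ on $\kappa$ containing all final segments. For $\beta<\kappa^+$ we have
$$j_U(\beta)\le j_{U\times W}(\kappa).\tag{7}$$
Here a set belongs to $U\times W$ if $U$-almost all of its sections belong to $W$. To prove (7) for $\beta>0$, fix a surjection $e:\kappa\to\beta$. The map
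$$[f]_U\longmapsto[(i,\alpha)\mapsto\operatorname{otp}(e[\alpha]\cap f(i))]_{U\times W}$$
is order preserving.

**Proposition 7.3.** *There are at most $\lambda'$ measures on $\lambda'$.*

*Proof.* We first count the measures on $j_U(\kappa)$, for a fixed measure $U$ on $\kappa$. By Lemma 5.2, each of them has the form $(F_s)_*Z$. Here $s$ is finite, $F_s$ is the inverse of $E^U_s$, and $Z$ is a generic measure on $j_U(\mathcal G)$ containing the domain of $F_s$. By Proposition 6.4 and Lemmas 7.2 and 6.3, there are at most $\lambda$ choices for $Z$.

Fix $Z$. By (6), $|j_U(\mathcal G)|\le\lambda'$. For fixed $x$ and $\xi$, the set of $s$ with $F_s(x)=\xi$ is a limit along $U$ of $\Delta$ sets, by Lemma 5.1(2). So it is in $\Delta'$ by Lemma 3.2.

Apply Lemma 3.2 again, this time to $Z$. It shows that the set of $s$ with $\operatorname{dom}F_s\in Z$ is in $\Delta'$. It also shows that comparison of the germs $[F_s]_Z$ is a $\Delta'$ prewellordering of this set. Hence there are at most $\lambda'$ such germs. Each germ determines $(F_s)_*Z$, so there are at most $\lambda'$ measures on $j_U(\kappa)$.

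It remains to show that countably many ordinals $j_U(\kappa)$ cover $\lambda'$. Since $S_\kappa$ is nonselfdual, there is a tree $T'$ on $\omega\times\kappa$ such that $\mathbb R\setminus p[T']$ is not $\kappa$-Suslin. Let $\sigma$ be the countable set of measures given by (F5) for $T'$, and put
$$\zeta=\sup_{\nu\in\sigma}j_{\nu\times W}(\kappa).$$
A wellfounded $T'_w$ has rank below $\kappa^+$. By (7), it has a $\sigma$-ranking into $\zeta$. So $\mathbb R\setminus p[T']$ is $\zeta$-Suslin, and therefore $\lambda'\le\zeta$.

Each $\nu\times W$ is isomorphic to a measure on $\kappa$. By countable completeness, every measure on $\lambda'$ concentrates below $j_{\nu\times W}(\kappa)$ for some $\nu\in\sigma$. The first part of the proof now gives the result. ∎

## 8. Proofs of the theorems

*Proof of Theorem 2.* Parts 1 and 2 were proved in Section 6, and part 4 is Proposition 7.3. The first assertion of part 3 is (1).

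For the second assertion, $j_U(\kappa)$ is a cardinal by Martin's theorem in (F4), and it is below $(\lambda')^+$ by (6). It has uncountable cofinality, since countably many functions into $\kappa$ have a pointwise strict bound. As $\operatorname{cf}\lambda'=\omega$, we get $j_U(\kappa)<\lambda'$. Applying this to $U\times W$ and using (7) gives $j_U(\alpha)<\lambda'$ for all $\alpha<\kappa^+$. ∎

*Proof of Theorem 1.* If $\operatorname{cf}\beta=\omega$, put $\lambda_0=\beta$. Otherwise let $\lambda_0$ be the least Suslin cardinal above $\beta$. Let $\lambda_{n+1}$ be the least Suslin cardinal above $\lambda_n^+$. By (F1) and (F2), the $\lambda_n$ are exactly the Suslin cardinals of cofinality $\omega$ with base $\beta$.

By Proposition 3.4, there are at most $\lambda_0$ measures on $\lambda_0$. By Theorem 2(4) and induction, there are at most $\lambda_n$ measures on $\lambda_n$ for every $n$. By Theorem 2(1), every $\lambda_n^+$ has the strong partition property. ∎

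For $\beta=\omega$, the cardinals $\lambda_n^+$ are the projective ordinals $\delta^1_{2n+1}$.
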